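# PROPER DIRECT IMAGES IN RIGID ANALYTIC GEOMETRY OF POSITIVE CHARACTERISTIC

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $f\colon X\to Y$ be a proper map of rigid analytic varieties over an algebraically closed complete non-archimedean field of characteristic $p>0$, and let $N$ be prime to $p$. We prove that the étale sheaves $R^if_*\mathbb Z/N$ are Zariski-constructible. More precisely, over each affinoid $\operatorname{Sp}A$ of $Y$ they come from constructible sheaves on $\operatorname{Spec}A$, and sheaves of this kind are stable under all proper direct images. Neither smoothness nor algebraizability of $f$ is assumed. We deduce that these sheaves are stable under the six operations. Along the way we prove a Riemann existence theorem in characteristic $p$ for étale covers of the complement of a hypersurface in a polydisc.

## 0. INTRODUCTION

This article proves the finiteness theorem for proper direct images in the étale cohomology of rigid analytic varieties of positive characteristic. We begin with the terms needed to state it.

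Throughout, $K$ is an algebraically closed field of characteristic $p>0$, complete for a non-trivial non-archimedean norm. An étale sheaf on a rigid analytic variety is *Zariski-constructible* if the variety has a locally finite partition into Zariski locally closed subsets on each of which the sheaf is locally constant with finite stalks. In characteristic $p$ this class is too large for a finiteness theorem. A local system on a punctured disc may have an essential singularity, and its cohomology can then be infinite; see **(3.4)**.

We therefore call a sheaf *algebraically constructible* if, on the members $\operatorname{Sp}A$ of some admissible affinoid covering, it is the inverse image of a constructible sheaf on $\operatorname{Spec}A$. Finite constant sheaves are examples. In characteristic zero the two notions agree, by a theorem of Hansen [**12**].

**Theorem.** *Let $f\colon X\to Y$ be a proper map of rigid analytic varieties over $K$, let $N$ be prime to $p$, and let $F$ be an algebraically constructible sheaf of $\mathbb Z/N$-modules on $X$. Then every $R^if_*F$ is algebraically constructible, and in particular Zariski-constructible.*

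*Proof.* See **(5.1)** and **(5.2)**.

As a corollary, algebraically constructible complexes are stable under the six operations, in the sense made precise in **(5.3)**.

In characteristic zero the theorem is due to Bhatt and Hansen [**5**, Theorem 3.10]. Their theory rests on resolution of singularities, generic smoothness, and the extension of étale covers across divisors. In characteristic $p$ the first is unavailable and the other two are false. For projective $f$ the theorem reduces to the algebraic case by Huber's comparison theorem [**13**]. Huber's finiteness theorems [**14**] concern bases of dimension at most one, and that of H. Kato [**17**] concerns algebraizable maps. For a general proper map in characteristic $p$, it was to our knowledge unknown whether $R^if_*\mathbb Z/N$ is locally constant on any dense Zariski-open subset.

Our argument for étale sheaves shares two features with Schoutens' construction of flatificators [**23**] for modules. The first is to record the failure of a property along a map by a canonical analytic subvariety. The second is the dévissage of [**23**, Theorem 3.3], whose Weierstrass step we use. An object over $A\langle T_1,\dots,T_n\rangle$ is trivial outside a hypersurface $g=0$. Wherever the ideal of coefficients of $g$, which is the flatificator of that hypersurface, does not vanish, Weierstrass Preparation replaces the object by one in fewer variables.

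For sheaves, flatness is replaced by local acyclicity, in the form given to it by Lu and Zheng [**18**] and by Fargues and Scholze [**9**, §IV.2]. We remove a variable by combining Elkik's algebraization [**8**] with a device of Deligne [**7**]; for related algebraization techniques see Gabber and Zavyalov [**11**]. The dévissage gives local acyclicity only over one small polydisc in the base. But the locus of failure is canonical, so its image under a proper map is analytic, and one polydisc is enough.

It remains to exclude essential singularities along this image. Here we do not blow up, as is done in [**23**], but use our second main result.

**Theorem.** *Let $g\in K\langle T_1,\dots,T_d\rangle$ have norm one and be distinguished of positive degree in each variable, and let $W$ be a finite étale cover of $\{g\neq0\}$. The following are equivalent.*

(i) *$W$ is the analytification of a finite étale cover of $\operatorname{Spec}K\langle T\rangle[1/g]$.*

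(ii) *On the generic line in each of the $d$ coordinate directions, $W$ has finite cohomology near the punctures.*

(iii) *The norms of the operators $\partial/\partial T_i$ on the part of $W$ above $|g|\ge\varepsilon$ grow at most polynomially in $1/\varepsilon$.*

*Proof.* See **(4.3)**.

For curves, the relation between ramification, cohomology and extension of covers was studied by Lütkebohmert [**19**], Huber [**15**] and Ramero [**21**]. Our approximation argument in Section 4 is modelled on Scholze's perfectoid Riemann extension theorem [**22**] and on Bhatt's quantitative form of it [**4**]. Condition (iii) is what allows us to return from the perfection to the cover itself.

**0.1. Notation and Terminology.** Rigid analytic varieties are regarded as adic spaces, and all sheaves are étale sheaves. We fix a prime $\ell\ne p$. Unless stated otherwise, the coefficient ring is $\Lambda=\mathbb F_\ell$.

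We use the operations on sheaves constructed in [**13**], with their standard properties: base change for $Rf_!$, including extension of the ground field; the projection and Künneth formulas; duality; and $f^!=f^*(n)[2n]$ for $f$ smooth of relative dimension $n$. Whenever $Rf_!$ or $f^!$ occurs, $f$ is separated and taut.

A bounded complex is *lisse* if its cohomology sheaves are locally constant with finite stalks. We put $F^\vee=R\mathcal Hom(F,\Lambda)$. The closed unit polydisc is $\mathbb B^n$. A *polydisc* is a closed polydisc with radii in $|K^\times|$. For affinoid algebras we refer to [**6**].

## 1. ALGEBRAIC SHEAVES

**1.1. Definition.** Let $A$ be an affinoid algebra and $\mathcal X$ a separated $A$-scheme of finite type. We write $\mathcal X^{\rm an}$ for its analytification, and $F^{\rm an}$ for the inverse image on $\mathcal X^{\rm an}$ of a complex $F$ on $\mathcal X$.

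A sheaf or complex on $\operatorname{Sp}A$ is *algebraic* if it is isomorphic to $F^{\rm an}$ for some $F\in D^b_c(\operatorname{Spec}A)$. It is thus algebraically constructible if it is locally algebraic. Both properties are preserved by tensor products and by inverse images, including extension of the ground field.

**1.2. Quoted results.** We will use the following theorems.

(1) For every torsion sheaf $F$ on $\operatorname{Spec}A$, we have $R\Gamma(\operatorname{Spec}A,F)\cong R\Gamma(\operatorname{Sp}A,F^{\rm an})$ ([**13**, §3.2], [**12**]).

(2) Direct image under a proper map of $A$-schemes of finite type commutes with analytification [**13**, Theorem 3.7.2]. The trace map of a smooth relative curve is compatible with analytification [**2**, §7.2].

(3) On a regular excellent Noetherian scheme of finite dimension with $\ell$ invertible, $F\mapsto F^\vee$ preserves $D^b_c$, and $F\cong F^{\vee\vee}$ (Gabber, [**16**, Exposé XVII]).

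(4) Inverse image under a regular map of Noetherian $\mathbb Z[1/\ell]$-schemes commutes with $Rj_*$ for open immersions $j$, and with $R\mathcal Hom(F,-)$ for constructible $F$. This follows from smooth base change and Popescu's theorem; see [**16**, Exposés XIV and XVII].

(5) If $(H,PH)$ is a Noetherian Henselian pair, with $P$ a non zero-divisor, then $H[1/P]$ and $\hat H[1/P]$ have equivalent categories of finite étale covers ([**8**], [**10**, §5.4]).

(6) Over an algebraically closed complete extension of $K$, the groups $H^i(X,\Lambda)$ of an affinoid variety $X$ are finite [**3**].

A constructible sheaf has a right resolution by direct images of finite constant sheaves under finite maps. Together with the Čech spectral sequence, this extends (6) to algebraically constructible sheaves on quasi-compact separated varieties.

We will apply (4) to $R[T]\to R\langle T\rangle$, for $R$ affinoid. This map is regular: it is flat, it induces isomorphisms of completed local rings at the maximal ideals of $R\langle T\rangle$, and $R[T]$ is excellent.

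The next three lemmas form one step of the dévissage. The first is the Weierstrass step in [**23**, Theorem 3.3].

**1.3. Lemma.** *Let $Y=\operatorname{Sp}A$ be a polydisc, possibly a point. Let $g\in A\langle T_1,\dots,T_n\rangle$ with $n\geq1$, and let $\mathfrak f\subset A$ be the ideal generated by its coefficients. Let $y\in Y(K)$ lie outside the zero set of $\mathfrak f$. Then there is a polydisc $Y'=\operatorname{Sp}A'\subset Y$ containing $y$ such that, after an automorphism of $K\langle T\rangle$, we have $g=uP$. Here $u$ is a unit of $A'\langle T\rangle$, and $P$ is a monic polynomial in $T_n$ with power-bounded coefficients in $A'\langle T_1,\dots,T_{n-1}\rangle$.*

*Proof.* The series $g(y)\in K\langle T\rangle$ is non-zero. After scaling and an automorphism, it has norm one and is distinguished in $T_n$. The coefficients of $g$ tend to zero, so $\|g-g(y)\|<1$ over a small polydisc $Y'$ around $y$. Hence $g$ is distinguished over $A'\langle T_1,\dots,T_{n-1}\rangle$, and Weierstrass Preparation applies. ∎

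*Remark.* At its zeros, $\mathfrak f$ is the flatificator of $A\langle T\rangle/(g)$; see [**23**, 1.1 and 1.2]. We only need that it is non-zero when $g$ is.

**1.4. Lemma.** *Let $R$ be an affinoid algebra and $P\in R[T]$ a monic polynomial with power-bounded coefficients. Put*
$$Z=\operatorname{Spec}R[T]/(P)=\operatorname{Spec}R\langle T\rangle/(P).$$
*Let $F$ be a constructible sheaf on $\operatorname{Spec}R\langle T\rangle$ which is lisse outside $Z$. Then there exist*

(1) *affine étale maps $V\to\operatorname{Spec}R[T]$ and $V'\to\operatorname{Spec}R\langle T\rangle$, both isomorphisms over $Z$, and a map $V'\to V$ over $R[T]$;*

(2) *a constructible sheaf $F_0$ on $V$, lisse outside $Z$, such that $F_0$ and $F$ have isomorphic inverse images on $V'$.*

*Proof.* By Weierstrass Division, $R[T]/(P^m)=R\langle T\rangle/(P^m)$ for all $m$. Hence the Henselizations $H$ and $H'$ of $R[T]$ and $R\langle T\rangle$ along $P$ have the same completion.

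Let $i$ and $j$ denote the inclusions of $Z$ and of its complement. The sheaf $F$ on $\operatorname{Spec}H'$ is determined by $j^*F$, $i^*F$ and the gluing map $i^*F\to i^*j_*j^*F$. By **(1.2.5)**, the lisse sheaf $j^*F$ comes from a lisse sheaf on $\operatorname{Spec}H[1/P]$. By **(1.2.4)**, the target of the gluing map is the same whether computed over $H$ or over $H'$.

Thus $F$ descends to a constructible sheaf on $\operatorname{Spec}H$, lisse outside $Z$. This sheaf and the comparison isomorphism are defined over étale neighbourhoods of $Z$. ∎

In this situation we always choose a projective $R$-scheme $\pi\colon\bar V\to\operatorname{Spec}R$ containing $V$ as an open subscheme, and extend $F_0$ by zero. Since $Z$ is finite over $R$, it is closed in $\bar V$. The map $V'\to V$ is regular, and its analytification is étale.

We have no control over $F_0$ at the boundary of $V$. The following form of Deligne's device shows that none is needed.

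**1.5. Lemma.** *Let $\pi\colon\bar M\to S$ be a proper map of rigid analytic varieties, and let $M\subset\bar M$ be open. Let $Z\subset M$ be a closed analytic subvariety of $\bar M$ which is finite over $S$. If $C\in D^+(\bar M)$ vanishes on $M\setminus Z$ and $R\pi_*C=0$, then $C$ vanishes on $M$.*

*Proof.* Let $j$ and $i$ be the inclusions of $M$ and $Z$. The composite $j_!j^*C\to C\to i_*i^*C$ is an isomorphism on stalks, so $i_*i^*C$ is a direct summand of $C$. Therefore $(\pi i)_*i^*C=0$. As $\pi i$ is finite, $i^*C=0$. ∎

Our first application is a comparison theorem. Statements of this kind occur in [**3**], [**12**] and [**13**]; we include a proof of the form that we need.

**1.6. Proposition.** *Let $A$ be an affinoid algebra and $F,G\in D^b_c(\operatorname{Spec}A)$. Then $R\mathcal Hom(F,G)$ lies in $D^b_c$, and*
$$R\mathcal Hom(F,G)^{\rm an}\cong R\mathcal Hom(F^{\rm an},G^{\rm an}).$$

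*Proof.* Direct image under a closed immersion commutes with $R\mathcal Hom$, so we may assume $A=K\langle T_1,\dots,T_d\rangle$. It suffices to show that
$$\alpha_F\colon(F^\vee)^{\rm an}\longrightarrow(F^{\rm an})^\vee$$
is an isomorphism for all $F$. Indeed, put $H=G^\vee$. By **(1.2.3)** we have $G=H^\vee$ and $R\mathcal Hom(F,G)=(F\otimes H)^\vee$, and we apply the assertion to $H$ and to $F\otimes H$.

We argue by induction on $d$, the case $d=0$ being trivial. We may assume that $F$ is a sheaf. It is lisse outside the zero set of a non-zero series. By **(1.3)**, we may take this to be the zero set $Z$ of a polynomial $P$ as in **(1.4)**, with $R=K\langle T_1,\dots,T_{d-1}\rangle$. Clearly $\alpha_F$ is an isomorphism outside $Z$.

Take $V$, $V'$, $F_0$ and $\pi$ as in **(1.4)**. By **(1.2.2)**, the counit $R\pi_*\pi^!\Lambda\to\Lambda$ induces a map $(\pi^!\Lambda)^{\rm an}\to(\pi^{\rm an})^!\Lambda$. Over the smooth curve $V^{\rm an}$ this is the identity of $\Lambda(1)[2]$. We obtain a map
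$$\alpha'\colon R\mathcal Hom(F_0,\pi^!\Lambda)^{\rm an}\longrightarrow R\mathcal Hom\bigl(F_0^{\rm an},(\pi^{\rm an})^!\Lambda\bigr).$$

By construction and duality, $R\pi^{\rm an}_*\alpha'$ is $\alpha_{R\pi_*F_0}$, which is an isomorphism by induction. Moreover, $\alpha'$ is an isomorphism on $V^{\rm an}\setminus Z$, where $F_0$ is lisse. Applying **(1.5)** to its cone shows that it is an isomorphism on $V^{\rm an}$.

Now pull back to $V'^{\rm an}$ and use **(1.2.4)**. It follows that $\alpha_F$ is an isomorphism on the image of $V'^{\rm an}$, which contains $Z$. ∎

**1.7. Corollary.**

(1) *Analytification is fully faithful on $D^b_c(\operatorname{Spec}A)$. Hence cones of maps of algebraic complexes are algebraic, and so are kernels, cokernels and extensions of algebraic sheaves. The assertion about sheaves also holds with coefficients $\mathbb Z/N$, for $N$ prime to $p$.*

(2) *Let $\nu\colon\operatorname{Sp}B\to\operatorname{Sp}A$ be finite and $L$ a sheaf on $\operatorname{Sp}B$. If $\nu_*L$ is algebraic, then so is $L$.*

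(3) *Let $C$ be an algebraically constructible complex on a variety $X$. There is a closed analytic subset of $X$ whose trace on each affinoid on which $C$ is algebraic is the Zariski closure of the support of $C$ on that affinoid.*

*Proof.* For (1), combine **(1.6)** with **(1.2.1)**. With coefficients $\mathbb Z/N$ we must compare the groups $\operatorname{Ext}^i(F,G)$. Filtering $G$, we may assume that it is killed by a prime $\ell$. Then
$$R\operatorname{Hom}_{\mathbb Z/N}(F,G)=R\operatorname{Hom}_{\mathbb F_\ell}(F\otimes^L\mathbb F_\ell,G).$$
Each degree involves only a bounded truncation of $F\otimes^L\mathbb F_\ell$, so the previous case applies.

For (2), let $I$ be the kernel of $\nu^*\nu_*\Lambda\to\Lambda$. Inspection of stalks shows that $L$ is the cokernel of the multiplication map $I\otimes\nu^*\nu_*L\to\nu^*\nu_*L$. Now apply (1).

For (3), the support of $C$ on such an affinoid $\operatorname{Sp}B$ comes from a constructible subset of $\operatorname{Spec}B$. Restriction to an affinoid subdomain is flat, and closure of constructible sets commutes with flat inverse image. Hence the closures glue. ∎

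## 2. THE DEFECT OF ACYCLICITY

**2.1. Definition.** Let $f_k\colon X_k\to Y$ be maps and $F_k\in D^b(X_k)$, for $k=1,2$. Let $p_1,p_2$ be the projections of $X_1\times_YX_2$, and put $\mathbb DF_1=R\mathcal Hom(F_1,f_1^!\Lambda)$. Evaluation gives a map
$$p_1^*F_1\otimes p_1^*\mathbb DF_1\otimes p_2^*F_2\longrightarrow p_1^*f_1^!\Lambda\otimes p_2^*F_2\longrightarrow p_2^!F_2 .$$
Its adjoint is a map
$$\gamma(F_1,F_2)\colon p_1^*\mathbb DF_1\otimes p_2^*F_2\longrightarrow R\mathcal Hom(p_1^*F_1,p_2^!F_2).$$

For $X\to Y$ and $F\in D^b(X)$, the *defect* $\Phi(F)$ is the cone of $\gamma(F,F)$. It is a complex on $X\times_YX$. Its vanishing is the criterion for universal local acyclicity of [**18**] and [**9**], but we only need the following formal properties.

**2.2. Lemma.**

(1) *The map $\gamma$ commutes with étale inverse image in either variable, and with restriction to open subsets of $Y$.*

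(2) *For proper $Y$-maps $\pi_k\colon X_k\to X'_k$, we have $R(\pi_1\times\pi_2)_*\gamma(F_1,F_2)\cong\gamma(R\pi_{1*}F_1,R\pi_{2*}F_2)$.*

(3) *If, for $k=1$ or for $k=2$, the map $f_k$ is smooth and $F_k$ is lisse, then $\gamma(F_1,F_2)$ is an isomorphism.*

(4) *If $X=Y$, then $\Phi(F)=0$ if and only if $F$ is lisse.*

*Proof.* Assertion (1) is clear.

In (2), the sources are identified by the Künneth formula and the duality $R\pi_{1*}\mathbb D\cong\mathbb DR\pi_{1*}$. The targets are identified by duality for $\pi_1\times1$, adjunction for $1\times\pi_2$, and base change. These identifications respect $\gamma$, because the duality isomorphism is itself the adjoint of the direct image of the evaluation map. This is the usual compatibility underlying the Lefschetz–Verdier formula; compare [**18**, §2].

For (3), we may assume $F_k=\Lambda$, by (1) and dévissage. Let $n$ be the relative dimension of $f_k$. If $k=1$, both sides are $p_2^*F_2(n)[2n]$. If $k=2$, then $p_1$ is smooth, so $p_1^*$ commutes with $R\mathcal Hom$ and $p_2^!\Lambda=p_1^*f_1^!\Lambda$. Both sides are then $p_1^*\mathbb DF_1$.

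In (4), the map is $F^\vee\otimes F\to R\mathcal Hom(F,F)$. It is an isomorphism exactly when $F$ is dualizable. The dualizable objects on a ringed site are the perfect complexes [**24**, Cohomology on Sites, Duals], and here these are the lisse ones. ∎

**2.3. Proposition.** *If $F$ is an algebraically constructible sheaf on $X$, then $\Phi(F)$ is algebraically constructible on $X\times_YX$.*

*Proof.* We may assume that $Y$ is affinoid. Any two affinoids of $X$ on which $F$ is algebraic can be replaced by their disjoint union, and this embeds as a closed subvariety of some $Y\times\mathbb B^n$. By **(2.2.1)** and **(2.2.2)**, we may therefore assume that $X=Y\times\mathbb B^n$ and that $F$ is algebraic.

Up to twist and shift, $\gamma(F,F)$ is then a map
$$p_1^*F^\vee\otimes p_2^*F\to R\mathcal Hom(p_1^*F,p_2^*F).$$
Both terms are algebraic by **(1.6)**, and so is the cone by **(1.7.1)**. ∎

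We call the closed analytic subset of $X\times_YX$ attached to $\Phi(F)$ by **(1.7.3)** the *critical locus* of $F$ over $Y$. It plays the role of the flatificator. The dévissage shows that it does not lie over the whole base.

**2.4. Proposition.** *Let $Y$ be a polydisc and $F$ an algebraic complex on $Y\times\mathbb B^n$. Then $\Phi(F)$ vanishes over some polydisc $Y'\subset Y$ with $\dim Y'=\dim Y$.*

*Proof.* We may assume that $F$ is a sheaf. Indeed, suppose that the assertion holds for $\bigoplus_i\mathcal H^i(F)$. Then all the maps $\gamma(\mathcal H^i(F),\mathcal H^j(F))$ are isomorphisms over $Y'$, and hence so is $\gamma(F,F)$.

We use induction on $n$. If $n=0$, choose $Y'$ inside the dense Zariski-open set where $F$ is lisse.

Let $n>0$ and $Y=\operatorname{Sp}A$. The sheaf $F$ comes from a constructible sheaf on $\operatorname{Spec}A\langle T\rangle$, lisse outside the zero set of some $g\neq0$. The ideal of coefficients of $g$ is non-zero, so we can apply **(1.3)** at a point outside its zero set. After shrinking $Y$, we are in the situation of **(1.4)**, with $R=A\langle T_1,\dots,T_{n-1}\rangle$.

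Take $Z$, $V$, $V'$, $F_0$ and $\pi$ as there, and denote their analytifications by the same letters. The complex $R\pi_*F_0$ is algebraic on $Y\times\mathbb B^{n-1}$. By induction, after shrinking $Y$ again, its defect vanishes. By **(2.2.2)**,
$$R(\pi\times\pi)_*\Phi(F_0)=0 .$$

The variety $V$ is smooth over $Y$, and $F_0$ is lisse on $V\setminus Z$. By **(2.2.3)**, the restriction of $\Phi(F_0)$ to $V\times_YV$ is supported on $Z\times_YZ$. The latter is finite over $\operatorname{Sp}R\times_Y\operatorname{Sp}R$. Hence **(1.5)** shows that $\Phi(F_0)$ vanishes on $V\times_YV$.

By **(2.2.1)**, the defects of $F$ and $F_0$ have the same inverse image on $V'\times_YV'$. So $\Phi(F)$ vanishes along $Z\times_YZ$. Outside $Z\times_YZ$ it vanishes by **(2.2.3)**. ∎

**2.5. Theorem.** *Let $f\colon X\to\mathbb B^d$ be proper, and let $F$ be an algebraically constructible sheaf on $X$. Then there is a non-zero $g\in K\langle T_1,\dots,T_d\rangle$ such that $Rf_*F$ is lisse on $\{g\ne0\}$.*

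*Proof.* Put $Y=\mathbb B^d$. Cover $X$ by finitely many affinoids on which $F$ is algebraic, and embed their disjoint union as a closed subvariety of $Y\times\mathbb B^n$. Apply **(2.4)** to the direct image of $F$ under this embedding. By **(2.2)**, we find that $\Phi(F)$ vanishes over some non-empty open $Y'\subset Y$.

The critical locus is defined locally, so it does not meet the inverse image of $Y'$. Since $X\times_YX$ is proper over $Y$, the image of the critical locus is a closed analytic subset of $Y$ [**6**, §9.6.3]. It misses $Y'$, and so lies in the zero set of some $g\neq0$.

Over $\{g\ne0\}$ we have $\Phi(F)=0$. Hence $\Phi(Rf_*F)=0$ there by **(2.2.2)**, and we conclude by **(2.2.4)**. ∎

## 3. COVERS OF A PUNCTURED DISC

In this section the ground field is any algebraically closed complete extension $\Omega$ of $K$. All the sheaves that occur are overconvergent, so we may compute their cohomology on the associated Berkovich spaces [**13**, §8.3]. There affinoid domains are compact, and we have excision.

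**3.1. Definition.** Let $D=\operatorname{Sp}\Omega\langle t\rangle$, and let $\nu\colon W\to D\setminus\{0\}$ be finite étale. For an interval $I\subset(0,1]$ with endpoints in $|\Omega|$, write $D_I$ for the set where $|t|\in I$, and $W_I$ for its inverse image. We say that $W$ has *finite cohomology* if $H^1_c(W_{(0,1)},\Lambda)$ is finite.

**3.2. Lemma.** *Let $f\colon X\to D$ be proper and $F$ an algebraically constructible sheaf on $X$.*

(1) *The groups $H^i_c(D_{(0,1)},Rf_*F)$ are finite.*

(2) *Suppose that $M=Rf_*F$ is lisse on $D\setminus\{0\}$. Let $L$ be one of its cohomology sheaves there, of rank $n$. Then the cover $W=\operatorname{Isom}(L,\Lambda^n)$ has finite cohomology.*

*Proof.* The groups in (1) are the compactly supported cohomology groups of $F$ on $f^{-1}(D_{(0,1)})$. This set is the complement, in the compact space $X$, of the disjoint compact spaces $f^{-1}(0)$ and $f^{-1}(D_{[1,1]})$. So (1) follows from **(1.2.6)** and excision.

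For (2), apply (1) to the $k$-fold fibre power of $X$ over $D$. By the Künneth formula, $H^*_c(D_{(0,1)},M^{\otimes k})$ is finite. A lisse sheaf on $D_{(0,1)}$ has compactly supported cohomology only in degrees $1$ and $2$, so the hypercohomology spectral sequence degenerates. As $L^{\otimes k}$ is a direct summand of a cohomology sheaf of $M^{\otimes k}$, the group $H^1_c(D_{(0,1)},L^{\otimes k})$ is finite for every $k\geq0$.

The cover $W$ is a subsheaf of sets of $(L^\vee)^{\oplus n}$, and every function on a finite $\mathbb F_\ell$-vector space is a polynomial. Hence $\nu_*\Lambda$ is a quotient of a finite direct sum of tensor powers of $L$. The kernel is lisse, so its $H^2_c$ is finite by Poincaré duality. Therefore $H^1_c(D_{(0,1)},\nu_*\Lambda)$ is finite. ∎

**3.3. Proposition.** *Suppose that $W$ has finite cohomology. Then there are $\rho_0\in|\Omega^\times|$ with $\rho_0<1$, and constants $c,r$, with the following property. For all $\rho<\rho_0$ in $|\Omega^\times|$, the operator $d/dt$ on $\mathcal O(W_{[\rho,\rho_0]})$ has norm at most $c\rho^{-r}$ for the supremum norm.*

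*Proof.* We first show that, for a suitable $\rho_0$, every $W_{[\rho,\rho_0]}$ is a disjoint union of closed annuli.

Let $J$ be a compact interval of positive length, and let $V$ be a connected component of $W_J$. By [**20**], $V$ is the complement of $e\geq1$ disjoint open discs in a smooth projective curve, say of genus $\gamma$. So its Euler characteristic is $2-2\gamma-e$. It is not a closed disc, since it carries a unit $t$ of non-constant absolute value. Thus $\chi(V)\le0$, with equality only if $V$ is a closed annulus.

Next let $I$ be an open interval and $V$ a connected component of $W_I$. Then $H^1(V,\mu_\ell)\neq0$. Otherwise $t$ would have an $\ell^k$-th root on $V$ for every $k$, and the finite cover $V\to D_I$ would factor through connected Kummer covers of arbitrarily large degree. By Poincaré duality, $\chi_c(W_I)\le0$ whenever the groups involved are finite.

If no $\rho_0$ were suitable, we could find infinitely many disjoint compact intervals $J_1,J_2,\dots$ in $(0,1)$ with $\chi(W_{J_i})\le-1$. Remove the first $k$ of them from $(0,1)$. What remains is a finite union of open intervals, over which $W$ has finite compactly supported cohomology by excision. Additivity now gives $\chi_c(W_{(0,1)})\le-k$ for every $k$, which is absurd.

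Let $V$ be a component of $W_{[\rho,\rho_0]}$, and $z$ a coordinate on this annulus. Since $V$ is étale over $D$, the function $u=z\,dt/dz$ is a unit. We have $d/dt=u^{-1}z\,d/dz$, and $z\,d/dz$ has norm at most one. So $d/dt$ has norm at most $\|u^{-1}\|$.

The absolute value of a unit on an annulus is a constant times a power of $|z|$, and for $t$ the exponent is non-zero. Hence $|u|=b|t|^\sigma$ on $V$, for some $b>0$ and $\sigma\in\mathbb Q$.

Any other coordinate has the form $az^{\pm1}(1+h)$ with $\|h\|<1$. It follows that $|u|$ does not depend on $z$, and is compatible with restriction to subannuli. Fix $\rho_1<\rho_0$. For $\rho\le\rho_1$, the pair $(b,\sigma)$ is then determined by the component of $W_{[\rho_1,\rho_0]}$ contained in $V$. So only finitely many pairs occur as $\rho$ and $V$ vary, and the estimate follows. ∎

**3.4. Example.** Let $h(x)$ be an entire function with infinitely many non-zero terms, all of degree prime to $p$. Let $\nu\colon W\to\mathbb A^{1,\rm an}$ be the cover $y^p-y=h(x)$.

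Over $|x|\le\rho$, with $\rho$ large, we have $\|y\|=\|h\|^{1/p}$ and $\|dy/dx\|=\|h\|/\rho$. The ratio grows faster than any power of $\rho$. By **(3.3)**, $W$ does not have finite cohomology at infinity. So the extension by zero of $\nu_*\Lambda$ is a Zariski-constructible sheaf on $\mathbb P^{1,\rm an}$ with infinite $H^1$. The hypothesis on $F$ in the first theorem of the introduction can therefore not be weakened to Zariski-constructibility.

## 4. RIEMANN EXISTENCE

**4.1. Definition.** Let $A=K\langle T_1,\dots,T_d\rangle$ with $d\geq1$. Let $g\in A$ have norm one and be distinguished of positive degree in each variable.

Any non-zero non-unit has this form after scaling and a linear change of coordinates. Indeed, it suffices to choose a basis over the residue field on none of whose vectors the leading form of the reduction of $g$ vanishes.

Let $W$ be a finite étale cover of $U=\{g\neq0\}$. For $\varepsilon\in|K^\times|$ with $\varepsilon\le1$, let $A_\varepsilon$ be the affinoid algebra of $\{|g|\ge\varepsilon\}$, and $E_\varepsilon$ that of its inverse image in $W$. We write $\|\cdot\|_\varepsilon$ for their supremum norms. The derivations $\partial_i=\partial/\partial T_i$ extend uniquely to $E_\varepsilon$. We call $W$ *moderate* if there are $r$ and $\varepsilon_0<1$ such that
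$$\|\partial_iw\|_\varepsilon\le\varepsilon^{-r}\|w\|_\varepsilon\qquad\text{for all }i,\ \varepsilon\le\varepsilon_0,\ w\in E_\varepsilon .$$

Let $\Omega_i$ be the completed algebraic closure of the fraction field of $K\langle T_j:j\ne i\rangle$, with the Gauss norm. The *generic line* in the $i$-th direction is the disc $\operatorname{Sp}\Omega_i\langle T_i\rangle$, with its natural map to $\mathbb B^d$. On it, $g$ has finitely many zeros. We say that $W$ has *finite cohomology near the punctures* of this line if each zero is the centre of a disc, containing no other zero, over which $W$ satisfies **(3.1)**.

For a reduced ring $B$ we write $B^{\rm perf}=B^{1/p^\infty}$. Supremum norms extend to perfections by $\|u^{1/p}\|=\|u\|^{1/p}$. The next lemma holds for every $W$, moderate or not.

**4.2. Lemma.** *Let $\varepsilon'\le\varepsilon$, let $\theta>1$, and let $u\in E_\varepsilon^{\rm perf}$.*

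(1) *We can write $u=\sum_ka_km_k$ as a finite sum, with $a_k\in A_\varepsilon^{\rm perf}$, $m_k\in E_{\varepsilon'}^{\rm perf}$ and $\|a_k\|_\varepsilon\|m_k\|_{\varepsilon'}\le\theta\|u\|_\varepsilon$.*

(2) *For $\delta=p^{-n}$, there exists $u'\in E_{\varepsilon'}^{\rm perf}$ such that*
$$\|u'\|_{\varepsilon'}\le\theta\|u\|_\varepsilon,\qquad\|g^\delta u-u'\|_\varepsilon\le\theta\varepsilon^\delta\|u\|_\varepsilon .$$

*Proof.* Let $\sum_km_k\otimes m'_k$ be the diagonal idempotent of the finite étale $A_{\varepsilon'}$-algebra $E_{\varepsilon'}$. The algebra $E_\varepsilon^{\rm perf}$ is its base change to $A_\varepsilon^{\rm perf}$, so
$$u=\sum_k\operatorname{Tr}(um_k')\,m_k.$$
An idempotent equals its own $p$-th root. We may therefore replace all $m_k$ and $m'_k$ by their $p^e$-th roots, and for large $e$ we get $\|m_k\|_{\varepsilon'}\|m'_k\|_{\varepsilon'}\le\theta$. The trace does not increase supremum norms. This proves (1).

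We next prove (2) for an element $a\in A_\varepsilon^{\rm perf}$, with an approximation $a'\in A^{\rm perf}$. Choose $\lambda\in K$ with $|\lambda|=\varepsilon$. On the reduced algebra $A_\varepsilon=A\langle\lambda/g\rangle$, the supremum norm is equivalent to the residue norm. So there is a constant $c$ such that, for all large $e$,
$$a^{p^e}=\sum_{j\ge0}b_j(\lambda/g)^j,\qquad b_j\in A,\quad b_j\to0,\quad\|b_j\|\le c\|a\|_\varepsilon^{p^e}.$$

Put $q=\delta p^e$, which we may assume to be an integer, and $b=\sum_{j\le q}b_j\lambda^jg^{q-j}\in A$. Then
$$\|b\|\le c\|a\|_\varepsilon^{p^e},\qquad\|g^qa^{p^e}-b\|_\varepsilon\le c\,\varepsilon^q\|a\|_\varepsilon^{p^e}.$$
For large $e$ we have $c^{1/p^e}\le\theta$, and $a'=b^{1/p^e}$ has the required properties.

In general, apply (1) with $\sqrt\theta$, approximate each $a_k$ in this way with $\sqrt\theta$, and take $u'=\sum_ka'_km_k$. ∎

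**4.3. Theorem.** *In the situation of **(4.1)**, the following are equivalent.*

(i) *$W$ is the analytification of a finite étale cover of $\operatorname{Spec}A[1/g]$.*

(ii) *$W$ has finite cohomology near the punctures of each of the $d$ generic lines.*

(iii) *$W$ is moderate.*

*Proof.* (i) $\Rightarrow$ (ii). The direct image of $\Lambda$ from $W$, extended by zero to $\mathbb B^d$, is algebraic. Restrict it to a disc around a puncture, and apply **(3.2.1)** with $f$ the identity.

(ii) $\Rightarrow$ (iii). Fix $i$, and let $T'$ denote the variables other than $T_i$. We first observe that $\|w\|_\varepsilon$ can be computed on the $i$-th generic line.

Since $g$ is distinguished of positive degree in $T_i$, the algebra $A$ is finite and free over $K\langle T',g\rangle$. Hence $E_\varepsilon$ is finite and projective over $B=K\langle T',g,\lambda/g\rangle$, where $|\lambda|=\varepsilon$. If $X^n+b_1X^{n-1}+\dots+b_n$ is the characteristic polynomial of $w$ over $B$, then
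$$\|w\|_\varepsilon=\max_k\|b_k\|^{1/k}.$$
The $b_k$ are Laurent series in $g$ with coefficients in $K\langle T'\rangle$. Their norms do not change under the isometric embedding $K\langle T'\rangle\to\Omega_i$, and the same formula holds over $\Omega_i$. This proves the observation.

It therefore suffices to bound $\partial_i$ on the generic line. On a disc around a puncture, with normalized coordinate $t$, we have $|g|=b|t|^m$ for some $b>0$ and $m\geq1$. So, for small $\varepsilon$, the set $\{|g|\ge\varepsilon\}$ is the union of a fixed affinoid and finitely many annuli
$$(\varepsilon/b)^{1/m}\le|t|\le\rho_0 .$$
Above the fixed affinoid, $\partial_i$ is a bounded operator. Above the annuli, **(3.3)** bounds its norm by a constant times a power of $1/\varepsilon$. Increasing $r$ and decreasing $\varepsilon_0$ absorbs the constants.

(iii) $\Rightarrow$ (i). Let $E$ be the $A[1/g]$-algebra of functions $w\in\mathcal O(W)$ of *polynomial growth*, meaning that $\|w\|_\varepsilon\le c\,\varepsilon^{-m}$ for some $c,m$ and all small $\varepsilon$. The main point is that $E$ is dense in $E_{\varepsilon_0}$. We first construct approximations in the perfection, and then project them back.

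*Step 1. The projection.* As $K$ is perfect and $W$ is étale over $\mathbb B^d$, the variables $T_1,\dots,T_d$ form a $p$-basis of $E_\varepsilon$. The operator
$$\sum_{0\le\nu_1,\dots,\nu_d<p}\frac{(-T)^\nu}{\nu!}\,\partial^\nu$$
is linear over $p$-th powers, fixes $1$, and kills the other monomials $T^\mu$ with all $\mu_i<p$. So its value at $w$ is $\kappa(w)^p$, for a unique $\kappa(w)\in E_\varepsilon$.

The map $\kappa$ is additive and satisfies $\kappa(w^p)=w$. By (iii), with $r\geq0$ and $s=d(p-1)r$,
$$\|\kappa(w)\|_\varepsilon^p\le\varepsilon^{-s}\|w\|_\varepsilon\qquad(\varepsilon\le\varepsilon_0).$$

Define $\Pi\colon E_\varepsilon^{\rm perf}\to E_\varepsilon$ by $\Pi(w^{1/p^e})=\kappa^e(w)$. This map is well defined and additive. It is the identity on $E_\varepsilon$, and it commutes with restriction in $\varepsilon$. Since $\sum_{e\geq1}p^{-e}\le1$, we have
$$\|\Pi(u)\|_\varepsilon\le\varepsilon^{-s}\|u\|_\varepsilon .\tag{1}$$

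*Step 2. Density.* Let $w\in E_{\varepsilon_0}$ with $\|w\|_{\varepsilon_0}\le1$, and let $0<\eta<1$. Choose $\varepsilon_0>\varepsilon_1>\varepsilon_2>\cdots$ decreasing so fast that the numbers $\tau_n=\varepsilon_n^{1/p^n}$, for $n\geq1$, are at most $\eta$ and tend to zero.

By **(4.2.1)**, after scaling, we can write $w=\sum_ka_km_k$ with $a_k\in A_{\varepsilon_0}^{\rm perf}$ and $m_k\in E_{\varepsilon_1}^{\rm perf}$, where $\|a_k\|_{\varepsilon_0}\le2$ and $\|m_k\|_{\varepsilon_1}\le1$.

Starting from $m_{k,1}=m_k$, apply **(4.2.2)** repeatedly, with $\delta=p^{-n}$ at the $n$-th step and with constants $\theta$ whose product is at most $2$. We obtain $m_{k,n}\in E_{\varepsilon_n}^{\rm perf}$ such that
$$\|m_{k,n}\|_{\varepsilon_n}\le2,\qquad\|g^{1/p^n}m_{k,n}-m_{k,n+1}\|_{\varepsilon_n}\le2\tau_n .$$

Since $A[1/g]$ is dense in $A_{\varepsilon_0}$, we can choose $b_k\in A^{\rm perf}[1/g]$ with $\|b_k-a_k\|_{\varepsilon_0}\le\eta$. Then $\|b_k\|_{\varepsilon_0}\le2$, and $\|b_k\|_\varepsilon\le c\,\varepsilon^{-m}$ for some $c,m$ and all $\varepsilon$. Put $\sigma_n=\sum_{1\le j<n}p^{-j}$, so that $\sigma_n\le1$, and
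$$v_n=g^{-\sigma_n}\sum_kb_km_{k,n}\in E_{\varepsilon_n}^{\rm perf}.$$

For $\varepsilon_n\le\varepsilon\le\varepsilon_0$ we have
$$\|v_n\|_\varepsilon\le2c\,\varepsilon^{-m-1},\qquad\|v_{n+1}-v_n\|_\varepsilon\le2c\,\varepsilon^{-m-1}\tau_n .$$
By (1), the sequence $\Pi(v_n)$ converges in each $E_\varepsilon$. The limits define a function $w'\in\mathcal O(W)$ with $\|w'\|_\varepsilon\le2c\,\varepsilon^{-m-1-s}$. Thus $w'\in E$.

At $\varepsilon_0$ we have the sharper estimates $\|v_1-w\|_{\varepsilon_0}\le\eta$ and $\|v_{n+1}-v_n\|_{\varepsilon_0}\le4\eta/\varepsilon_0$. Since $\Pi(w)=w$, they give
$$\|w'-w\|_{\varepsilon_0}\le4\eta\,\varepsilon_0^{-s-1}.$$
As $\eta$ is arbitrary, $E$ is dense in $E_{\varepsilon_0}$. The same holds for every smaller value of $\varepsilon_0$.

*Step 3. Algebraization.* A function on $U$ of polynomial growth becomes bounded after multiplication by a power of $g$. By the Riemann extension theorem [**1**], it lies in $A[1/g]$. In particular, $U$ is connected, so $W$ has constant degree $n$. Moreover, the traces and characteristic polynomials of elements of $E$ have their values and coefficients in $A[1/g]$.

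Let $y\in U(K)$. By Step 2, some $w\in E$ takes distinct values at the $n$ points above $y$. Let $\chi$ be its characteristic polynomial and $\Delta\in A[1/g]$ the discriminant of $\chi$, so that $\Delta(y)\neq0$. Over $\{\Delta\neq0\}$, the cover $W$ is given by the equation $\chi=0$.

The coordinates of any $u\in E$ in the basis $1,w,\dots,w^{n-1}$ are obtained from the traces of the $uw^j$ by Cramer's rule, with denominator $\Delta$. Hence
$$E[1/\Delta]=A[1/g\Delta][X]/(\chi).$$
As $y$ varies, the discriminants generate the unit ideal of the Jacobson ring $A[1/g]$. So $E$ is finite étale over $A[1/g]$, and its analytification is $W$. ∎

## 5. THE FINITENESS THEOREM

**5.1. Theorem.** *Let $f\colon X\to Y$ be a proper map of rigid analytic varieties over $K$, with $Y$ affinoid. Let $N$ be prime to $p$, and let $F$ be an algebraically constructible sheaf of $\mathbb Z/N$-modules on $X$. Then every $R^if_*F$ is algebraic.*

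*Proof.* The sheaf $F$ has a finite filtration whose quotients are algebraically constructible and killed by primes. By **(1.7.1)** and the long exact sequence, we may assume that the coefficient ring is $\Lambda=\mathbb F_\ell$.

We use induction on $d=\dim Y$. By Noether Normalization there is a finite map $Y\to\mathbb B^d$, so **(1.7.2)** allows us to assume $Y=\mathbb B^d$. If $d=0$, the assertion is **(1.2.6)**. Let $d>0$, and put $L=R^if_*F$.

By **(2.5)**, the complex $Rf_*F$ is lisse on $U=\{g\neq0\}$ for some $g\ne0$. Multiplying $g$ by $T_1$ and changing coordinates, we may assume that $g$ is as in **(4.1)**. Let $n$ be the rank of $L$ on $U$, and let
$$\nu\colon W=\operatorname{Isom}(L|_U,\Lambda^n)\longrightarrow U.$$

Pull $f$ back to a small disc around a puncture of one of the generic lines. By proper base change, we are in the situation of **(3.2.2)**. Hence $W$ has finite cohomology near every puncture. By **(4.3)**, $W$ is algebraic. Consequently $j_!\nu_*\Lambda$ is an algebraic sheaf on $\mathbb B^d$, where $j$ is the inclusion of $U$.

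The sheaf $L|_U$ embeds in $\nu_*\nu^*L\cong(\nu_*\Lambda)^n$. The quotient is lisse, and it too becomes constant on $W$, because $W$ is a torsor under $\operatorname{GL}_n(\Lambda)$. So the quotient also embeds in a finite sum of copies of $\nu_*\Lambda$. Thus $j_!j^*L$ is the kernel of a map of algebraic sheaves, and is algebraic by **(1.7.1)**.

Let $\iota$ be the inclusion of the hypersurface $g=0$. By proper base change and induction, $\iota^*L$ is algebraic. Therefore $L$, being an extension of $\iota_*\iota^*L$ by $j_!j^*L$, is algebraic by **(1.7.1)**. ∎

*Remark.* Taking $f$ to be the identity, we see that an algebraically constructible sheaf on an affinoid variety is algebraic.

**5.2. Corollary.** *Let $f\colon X\to Y$ be any proper map of rigid analytic varieties over $K$, and let $F$ be as in **(5.1)**. Then every $R^if_*F$ is algebraically constructible and Zariski-constructible.*

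*Proof.* The first assertion is local on $Y$, so it follows from **(5.1)**. For the second, we show that any algebraically constructible sheaf $L$ on $Y$ is Zariski-constructible.

Suppose first that $L$ is killed by $\ell$. Let $Y_1$ be its critical locus for the identity map of $Y$. This is a closed analytic subset, and $L$ is lisse on its complement by **(2.2.4)**. It is nowhere dense, because on each affinoid $L$ is lisse on a dense Zariski-open set. For general $L$, filter it as in **(5.1)**, and let $Y_1$ be the union of the critical loci of the quotients.

Now repeat the argument on $Y_1$. The dimension drops locally at each step, so the resulting partition is locally finite. ∎

**5.3. Corollary.** *Algebraically constructible complexes of $\mathbb F_\ell$-modules have the following properties.*

(1) *They are stable under $\otimes$, $R\mathcal Hom$, $f^*$ and $f^!$, and under $Rf_*$ for proper $f$.*

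(2) *They are stable under Verdier duality, and satisfy biduality.*

(3) *Let $f=\bar f\circ j$, with $j\colon X\to\bar X$ a Zariski-open immersion and $\bar f$ proper. If $F$ is algebraically constructible on $\bar X$, then $Rf_!j^*F$ and $Rf_*j^*F$ are algebraically constructible.*

*Proof.* The assertions about $\otimes$ and $f^*$ are clear, and the one about $R\mathcal Hom$ is **(1.6)**. Proper direct images are covered by **(5.1)**, **(1.7.1)** and the hypercohomology spectral sequence.

Locally, any $f$ is a closed immersion $\iota$ followed by a projection with fibre $\mathbb B^n$. Since $\iota^!G=\iota^*R\mathcal Hom(\iota_*\Lambda,G)$, we obtain stability under $f^!$.

For (2), embed an affinoid open in some $\mathbb B^n$. Verdier duality then becomes $F\mapsto F^\vee(n)[2n]$, and we apply **(1.6)** and **(1.2.3)**.

For (3), note that $j_!j^*F=j_!\Lambda\otimes F$ and $Rj_*j^*F=R\mathcal Hom(j_!\Lambda,F)$. Both are algebraically constructible by (1), and we apply $R\bar f_*$. ∎

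## REFERENCES

[**1**] W. Bartenwerfer, *Der erste Riemannsche Hebbarkeitssatz im nichtarchimedischen Fall*, J. reine angew. Math. 286/287 (1976).

[**2**] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[**3**] V. Berkovich, *Finiteness theorems for vanishing cycles of formal schemes*, Israel J. Math. 210 (2015).

[**4**] B. Bhatt, *On the direct summand conjecture and its derived variant*, Invent. Math. 212 (2018).

[**5**] B. Bhatt and D. Hansen, *The six functors for Zariski-constructible sheaves in rigid geometry*, Compos. Math. 158 (2022).

[**6**] S. Bosch, U. Güntzer and R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.

[**7**] P. Deligne, *Théorèmes de finitude en cohomologie $\ell$-adique*, in SGA 4½, Lecture Notes in Math. 569, Springer, 1977.

[**8**] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. École Norm. Sup. 6 (1973).

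[**9**] L. Fargues and P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[**10**] O. Gabber and L. Ramero, *Almost Ring Theory*, Lecture Notes in Math. 1800, Springer, 2003.

[**11**] O. Gabber and B. Zavyalov, *Algebraization techniques and rigid-analytic Artin–Grothendieck vanishing*, arXiv:2402.08741.

[**12**] D. Hansen, *Vanishing and comparison theorems in rigid analytic geometry*, Compos. Math. 156 (2020).

[**13**] R. Huber, *Étale Cohomology of Rigid Analytic Varieties and Adic Spaces*, Vieweg, 1996.

[**14**] R. Huber, *A finiteness result for the compactly supported cohomology of rigid analytic varieties*, J. Algebraic Geom. 7 (1998); *II*, Ann. Inst. Fourier 57 (2007).

[**15**] R. Huber, *Swan representations associated with rigid analytic curves*, J. reine angew. Math. 537 (2001).

[**16**] L. Illusie, Y. Laszlo and F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).

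[**17**] H. Kato, *Étale cohomology of algebraizable rigid analytic varieties via nearby cycles over general bases*, arXiv:2011.09880.

[**18**] Q. Lu and W. Zheng, *Categorical traces and a relative Lefschetz–Verdier formula*, Forum Math. Sigma 10 (2022).

[**19**] W. Lütkebohmert, *Riemann's existence problem for a $p$-adic field*, Invent. Math. 111 (1993).

[**20**] M. van der Put, *The class group of a one-dimensional affinoid space*, Ann. Inst. Fourier 30 (1980).

[**21**] L. Ramero, *Local monodromy in non-archimedean analytic geometry*, Publ. Math. IHÉS 102 (2005).

[**22**] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).

[**23**] H. Schoutens, *Rigid analytic flatificators*, Quart. J. Math. Oxford 50 (1999).

[**24**] *The Stacks Project*, stacks.math.columbia.edu.
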